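\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TO}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Gam}{\boldsymbol{\Gamma}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SO}{SO}

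\begin{document}
\title[Resonances of geometrically finite manifolds]{Sharp resonance bounds for geometrically finite hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Gamma\backslash\Hh^{n+1}$ be a non-elementary geometrically finite hyperbolic manifold of infinite volume whose limit set has dimension $\delta$. We prove that $X$ has $O(R^{n+1}(1+|T|/R)^{\delta}+D_X(7R))$ resonances in the disc $|s-iT|\le R$, where $D_X$ is an explicit sum over the small divisors of the cusp holonomies. This gives the fractal Weyl upper bound for cusps of every rank. It also gives the optimal global bound $O(R^{n+1})$, unconditionally in dimension three and under a weak Diophantine condition in higher dimensions. We show that the term $D_X$ is necessary: in every dimension $n+1\ge4$, the resonance counting function can exceed any prescribed function along a sequence of radii.
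\end{abstract}

\maketitle

\section{Introduction and results}

Let $\Gamma$ be a non-elementary, torsion-free, \emph{geometrically finite} discrete group of orientation-preserving isometries of $\Hh^{n+1}$, and suppose that $X:=\Gamma\backslash\Hh^{n+1}$ has infinite volume. Let $\Delta_X$ be the Laplacian of $X$, let $\Lambda\subset\partial\Hh^{n+1}$ be the limit set of $\Gamma$, and put
\[
\delta:=\dim_H\Lambda .
\]

By Lax--Phillips \cite{LP}, the spectrum of $\Delta_X$ consists of $[n^2/4,\infty)$ and finitely many eigenvalues. Guillarmou--Mazzeo \cite[Theorem 1.1]{GM} proved that the resolvent
\[
R_X(s)=\big(\Delta_X-s(n-s)\big)^{-1}\colon C_0^\infty(X)\to C^\infty(X)
\]
extends meromorphically from $\{\Rea s>n/2\}$ to $\C$, with poles of finite rank. These poles are the \emph{resonances} of $X$. As in \cite{BG}, the multiplicity $m_X(s)$ of a resonance is the rank of the residue. We write $\mathcal R_X$ for the resonances listed with multiplicity, and set
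\[
N_X(R,T):=\#\{s\in\mathcal R_X:\ |s-iT|\le R\},\qquad N_X(R):=N_X(R,0).
\]

If $X$ has \emph{no cusps}, two upper bounds are classical. The first is the global bound
\begin{equation}\label{global}
N_X(R)=O(R^{n+1})
\end{equation}
of Patterson--Perry \cite{PP}; see also \cite{GZb,CV,Bo}. The second is the fractal Weyl bound
\begin{equation}\label{fractal}
N_X(R,T)=O_R\big((1+|T|)^{\delta}\big),
\end{equation}
due to Zworski \cite{Zw} and Guillop\'e--Lin--Zworski \cite{GLZ} for surfaces and Schottky groups, and to Datchev--Dyatlov \cite{DD} in general. Improvements of \eqref{fractal} near the critical line, again without cusps, can be found in \cite{Dy,Cu,So}.

Much less is known if $X$ has cusps. Guillop\'e--Zworski \cite{GZa} proved \eqref{global} for surfaces, and Guillarmou \cite{Gu} obtained a polynomial bound for rational cusps. The best general result is due to Borthwick--Guillarmou \cite{BG}. If the holonomy angles of the cusps satisfy a polynomial Diophantine condition, they show
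\[
N_X(R)=O\big(R^{n+1}(\log R)^{n+2}\big).
\]
For other angles their bound can grow arbitrarily fast. They leave open whether \eqref{global} holds for cusps of non-maximal rank, even rational ones, and whether the dependence on the angles is genuine. That some Diophantine condition may be needed for polynomial growth had been suggested in \cite[Section 1.2]{GM}.

The fractal Weyl bound for geometrically finite manifolds was conjectured by Datchev \cite{Da} and is listed as an open problem in \cite{DD}. Naud--Pohl--Soares \cite{NPS} announced it, with a logarithmic loss, for finite covers of Hecke triangle surfaces. In general dimension the known bound in a strip up to height $T$ is $O(T^{n+2})$, see \cite{BG}.

To state our results we need to measure the small divisors of a cusp. The group of a cusp of rank $k$ has a subgroup of finite index isomorphic to $\Z^k$ which acts on a horosphere $\R^{n-k}\times\R^k$ by screw motions. Fix such a subgroup and generators $(y,u)\mapsto(A_jy,u+l_j)$, $1\le j\le k$. The commuting orthogonal matrices $A_1,\dots,A_k$ have joint eigenvalues
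\[
(e^{2\pi i\lambda_{q,1}},\dots,e^{2\pi i\lambda_{q,k}}),\qquad \lambda_q\in\R^k/\Z^k,\quad 1\le q\le n-k.
\]
For $\beta\in\N_0^{n-k}$ put $\lambda_\beta:=\sum_q\beta_q\lambda_q$, and let $b_\beta\in[0,\frac12]$ be the distance from $\lambda_\beta$ to $\Z^k$ in the maximum norm. Define
\[
D_X(R):=R\sum_{\text{cusps}}\ \sum_{|\beta|\le R,\ b_\beta\neq0}\log\frac1{b_\beta}.
\]

Our main result treats both counting problems at once.

\begin{thm}\label{main}
There exists $C=C(X)$ such that for all $R\ge1$ and all $T\in\R$,
\[
N_X(R,T)\le C\,R^{n+1}\Big(1+\frac{|T|}{R}\Big)^{\delta}+C\,D_X(7R).
\]
\end{thm}

Taking $T=0$ we obtain the optimal global bound.

\begin{cor}\label{corglobal}
Suppose that there is $C$ such that, at every cusp, $b_\beta\ge e^{-C|\beta|}$ whenever $b_\beta\ne0$. Then $N_X(R)=O(R^{n+1})$.
\end{cor}

Indeed, a cusp of rank $k\ge1$ then contributes $O(R^{n-k+2})$ to $D_X(R)$. The hypothesis is weaker than the Diophantine condition of \cite{BG}. It holds if the holonomies have finite order, and hence for all $X$ of dimension at most three. By Liouville's inequality it also holds if $\Gamma\subset\SO(n+1,1)$ has algebraic entries.

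Keeping $R$ fixed instead, we obtain the conjectured fractal Weyl bound in infinite volume, with no loss and no condition on the cusps.

\begin{cor}\label{corfractal}
For every $\sigma\in\R$, as $T\to+\infty$,
\begin{align*}
\#\{s\in\mathcal R_X:\ \Rea s\ge\sigma,\ |\Ima s-T|\le1\}&=O_\sigma(T^{\delta}),\\
\#\{s\in\mathcal R_X:\ \Rea s\ge\sigma,\ |\Ima s|\le T\}&=O_\sigma(T^{1+\delta}).
\end{align*}
\end{cor}

Our second result shows that both terms in the global bound are attained.

\begin{thm}\label{lower}
Let $n\ge3$. For every $A\in\SO(n-1)$ with $A^2\ne1$ there is a manifold $X=X_A$ as above, with three cusps of rank one and holonomies $A$, $A$, $A^{-2}$, such that
\[
N_X(R)\ge c\,\big(R^{n+1}+D_X(R/8)\big)\qquad\text{for all }R\ge1/c .
\]
The constant $c>0$ depends only on $n$.
\end{thm}

\begin{cor}\label{corwild}
For every $n\ge3$ and every function $F\colon[1,\infty)\to[1,\infty)$ there is a geometrically finite hyperbolic manifold $X$ of dimension $n+1$ such that $N_X(R)\ge F(R)$ for arbitrarily large $R$. In particular, $N_X$ need not be polynomially bounded.
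\end{cor}

To deduce this, let $A$ be the rotation of a plane by the angle $2\pi\lambda$. For a dense $G_\delta$ set of $\lambda$ we have $0<\dist(m\lambda,\Z)<e^{-F(8m)}$ for infinitely many $m\in\N$, and for these $m$ we have $D_X(m)\ge mF(8m)$.

The proof of Theorem~\ref{main} develops the idea of Naud--Pohl--Soares \cite{NPS}. Following \cite{GLZ}, they let a transfer operator act on a thickening of the limit set whose width is tied to the spectral parameter. Following Mayer \cite{Ma}, they isolate the divergence caused by the cusp in a finite-rank operator built from Taylor coefficients and Lerch zeta functions, and they estimate its contribution to the determinant separately. We use this strategy, but none of the statements of \cite{NPS}. The use of transfer operators for the global problem was proposed in \cite[Section 1]{BG}. Theorem~\ref{lower} rests on a phenomenon studied by Selberg \cite{Se}: eigenvalues of a twisted Laplacian pile up when the character at a cusp tends to $1$.

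\section{Proof of the upper bound}

Throughout, $\Hh^{n+1}=\{(t,x):t>0,\ x\in\R^n\}$, $e(x):=e^{2\pi ix}$, and $\Gam$ is Euler's Gamma function. For a M\"obius transformation $g$ we write $|g'|$ for its conformal factor and put $\pi_s(g)f:=|g'|^s\,f\circ g$. Constants $C,c>0$ may change from line to line. Unless stated otherwise, they do not depend on $R$, $T$, $s$, or the parameters $N$, $r$ introduced below.

We first describe the plan. The limit set need not be totally disconnected, so we build a transfer operator $\TO_s$ from a smooth partition of unity. It acts on functions with $N\asymp R$ derivatives, measured at the scale $r\asymp R/(R+|T|)$ (Sections~\ref{sec:limit} and~\ref{sec:spaces}). Up to an operator of small norm, $\TO_s$ has rank $O(N^nr^{-\delta})$ (Section~\ref{sec:approx}). The deepest part of a cusp is a twisted lattice sum, which we continue in $s$ and split into Fourier modes (Section~\ref{sec:merom}). We then bound a determinant by treating each branch and each mode according to its own size, which avoids logarithmic losses. Finally we show that the zeros of this determinant control the resonances (Section~\ref{sec:det}).

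\subsection{The limit set and its cusps}\label{sec:limit}

Since $X$ has infinite volume, the domain of discontinuity $\Omega$ is non-empty, and we may assume $\infty\in\Omega$. Fix a closed cube $U\subset\Omega\cap\R^n$ whose translates $\gamma U$ are pairwise disjoint and avoid a neighbourhood of $\infty$. Then $\cK:=\Lambda\cup\Gamma U$ is a compact $\Gamma$-invariant subset of $\R^n$. Let $k_*$ be the largest rank of a cusp, with $k_*=0$ if there is none, and fix $o\in\Hh^{n+1}$.

We use the following standard facts. For (G1)--(G3) see \cite{Bow}, and for (G4) see \cite{Su,Ni,DOP}.
\begin{enumerate}
\item[(G1)] Every $x\in\Lambda$ is a parabolic fixed point or a conical limit point. In the second case $\sup_{\gamma\in\Gamma}|\gamma'(x)|=\infty$.
\item[(G2)] Let $p$ be a parabolic fixed point of rank $k$, and let $\kappa(x):=(x-p)/|x-p|^2$. There are an orthogonal splitting $z=(y,u)\in\R^{n-k}\times\R^k$ and a lattice $\LL\subset\R^k$ such that the chosen abelian subgroup at $p$ is $\{g_l=\kappa^{-1}\sigma_l\kappa:\ l\in\LL\}$, where
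\[
\sigma_l(y,u)=\big(y_*+A_l(y-y_*),\,u+l\big).
\]
The coordinate $y$ is bounded on $\kappa(\cK\setminus\{p\})$. (A sufficiently deep standard parabolic region at $p$ misses $\Lambda$ and the orbit of any given compact subset of $\Omega$.)
\item[(G3)] There is a $\Gamma$-invariant family of disjoint open horoballs, one at each parabolic fixed point, which misses any given compact subset of $\Hh^{n+1}$. If $\mathcal C$ is a closed metric neighbourhood of the convex hull of $\Lambda$, then $\Gamma$ acts cocompactly on the part of $\mathcal C$ outside these horoballs.
\item[(G4)] We have $\delta>k_*/2$ and $\#\{\gamma\in\Gamma:d(o,\gamma o)\le\tau\}\le Ce^{\delta\tau}$.
\end{enumerate}

Stratmann--Urba\'nski \cite{SU} showed that $\Lambda$ has box dimension $\delta$. We need the following precise form, which is stated for Hecke groups in \cite[Proposition 2.1]{NPS}.

\begin{propo}\label{cover}
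For $0<\rho\le1$, the set $\Lambda$ is covered by $C\rho^{-\delta}$ balls of radius $\rho$.
\end{propo}

\begin{proof}
Let $x$ run through a $\rho$-separated subset of $\Lambda$. The points $w_x=(\rho,x)$ are $c$-separated in $\Hh^{n+1}$, and the vertical segments from $(1,x)$ to $w_x$ lie in a fixed set $\mathcal C$ as in (G3). Choose the horoballs to miss $\{1\}\times\Lambda$, and let $B$ be a compact ball whose translates cover the rest of $\mathcal C$. The lowest point of the segment outside the horoballs lies in some $\gamma B$. Then
\[
d(o,\gamma o)+d(\gamma o,w_x)\le\log(1/\rho)+C,
\]
and $\gamma^{-1}w_x$ lies in $B$ or in one of the finitely many horoballs whose closure meets $B$.

In cusp coordinates $(t,y,u)$, the part of $\mathcal C$ in such a horoball lies in $\{t\ge c,\ |y|\le Ct\}$, and its points within distance $\tau$ of $o$ satisfy $|u|^2\le Ce^\tau t$. The $1$-neighbourhood of these points therefore has volume at most
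\[
C\int_c^\infty t^{n-k}(e^\tau t)^{k/2}\,\frac{dt}{t^{n+1}}\le Ce^{k\tau/2}.
\]
Hence each $\gamma$ occurs for at most $C(e^{-d(o,\gamma o)}/\rho)^{k_*/2}$ points $x$. By (G4), the sum of these numbers over $d(o,\gamma o)\le\log(1/\rho)+C$ is $O(\rho^{-\delta})$.
\end{proof}

\subsection{Function spaces and transfer operators}\label{sec:spaces}

Let $N\in\N$ and $0<r\le\frac12$. For a function $f$ of class $C^N$ near $x\in\R^n$ put
\[
[f]_{x,\rho}:=\sum_{|\alpha|\le N}\frac{|\partial^\alpha f(x)|}{\alpha!}\,\rho^{|\alpha|}.
\]
Multiplying and substituting Taylor polynomials shows that $[f_1f_2]_{x,\rho}\le[f_1]_{x,\rho}[f_2]_{x,\rho}$, and that $[f\circ g]_{x,\rho}\le[f]_{g(x),\rho'}$ if each component of $g$ satisfies $[g_i-g_i(x)]_{x,\rho}\le\rho'$.

A M\"obius transformation with pole $x_0$ has the form $g(x)=x_1+|g'(x)|\,O(x-x_0)$, with $O$ orthogonal and $|g'(x)|$ proportional to $|x-x_0|^{-2}$. Suppose that $|x-x_0|\ge c_0$. Cauchy's estimates on the polydisc of radius $c|x-x_0|$ about $x$ give, for small $r$,
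\[
[g_i-g_i(x)]_{x,r}\le|g'(x)|(\sqrt n\,r+Cr^2),\qquad \big[\log|g'|-\log|g'(x)|\big]_{x,r}\le Cr.
\]
Hence, with $C=C(n,c_0)$ and for $r\le1/C$,
\begin{equation}\label{moeb}
[\pi_s(g)f]_{x,r}\le e^{C|s|r}\,|g'(x)|^{\Rea s}\,[f]_{gx,\,2n|g'(x)|r}.
\end{equation}

By a \emph{cutoff} we mean a smooth function $\chi$ with values in $[0,1]$, depending on $N$, such that
\[
|\partial^\alpha\chi|\le(CN)^{|\alpha|}\qquad(|\alpha|\le3N).
\]
Then $[\chi]_{x,\rho}\le e^{CN\rho}$. Cutoffs are obtained by convolving an indicator function with $3N$ mollifiers of width $c/N$, see \cite[Theorem 1.4.2]{Ho}. They were used to count resonances in \cite{GZb,BG}. Products of cutoffs give partitions of unity subordinate to a fixed finite open cover of a compact set. All support conditions below are independent of $N$.

Let $\Lambda(r)$ be the closed $r$-neighbourhood of $\Lambda$ in $\R^n$. We work in the Banach space
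\[
\cB:=\Big\{f\in C^N(\R^n):\ \|f\|:=\sup_x\frac{[f]_{x,r}}{W(x)}<\infty\Big\},\qquad
W(x):=\max\Big(1,\frac{\dist(x,\Lambda)}r\Big)^N.
\]
The weight $W$ localizes the norm to $\Lambda(r)$. Let $\Pi_zf$ denote the Taylor polynomial of $f$ at $z$ of degree less than $N$. It has at most $N^n$ coefficients.

\begin{lem}\label{taylor}
There is $C_1\ge2n$, depending only on $n$, such that the following holds for $0<\tau\le r$.
\begin{enumerate}
\item If $x\in\Lambda(r)$ and $|x-z|_\infty\le\tau$, then $[f-\Pi_zf]_{x,\tau}\le(C_1\tau/r)^N\|f\|$.
\item If $Y\subset\Lambda(r)$ is covered by $m$ balls of radius $r$, there is a linear map $\Pi\colon\cB\to C_0^\infty(\R^n)$, depending on at most $C_1N^nm(r/\tau)^n$ Taylor coefficients of $f$, such that
\[
[f-\Pi f]_{x,\tau}\le(C_1\tau/r)^N\|f\|\quad(x\in Y),\qquad [\Pi f]_{x,\tau}\le C_1^N\|f\|\quad(x\in\R^n).
\]
\end{enumerate}
\end{lem}

\begin{proof}
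On the segment from $z$ to $x$ we have $|\partial^\nu f|/\nu!\le(C/r)^N\|f\|$ for $|\nu|=N$. Taylor's formula gives
\[
\frac{|\partial^\alpha(f-\Pi_zf)(x)|}{\alpha!}\le\sum_{\nu\ge\alpha,\ |\nu|=N}\binom\nu\alpha\tau^{N-|\alpha|}(C/r)^N\|f\|.
\]
Multiplying by $\tau^{|\alpha|}$ and summing over $\alpha$ proves (1).

For (2), mollify the indicator function of $[-\frac12,\frac12]^n$ to get a cutoff $\chi$ supported in $(-1,1)^n$ whose integer translates sum to $1$. Put
\[
\Pi f(x):=\sum_z\chi\big((x-z)/\tau\big)\,\Pi_zf(x),
\]
summed over the $z\in\tau\Z^n$ for which $z+[-\tau,\tau]^n$ meets $Y$. At most $2^n$ terms contribute at any point $x$. For these we have $[\chi((\cdot-z)/\tau)]_{x,\tau}\le C^N$ and $[\Pi_zf]_{x,\tau}\le[f]_{z,2\tau}\le C^N\|f\|$. This gives the second estimate. The first follows from (1), since the cutoffs sum to $1$ near each point of $Y$.
\end{proof}

We now choose the branches of the transfer operator.

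\begin{propo}\label{branches}
Let $0<\theta\le\frac14$. There is a countable family of elements $g_j\in\Gamma$, uniformly bounded compact sets $S_j\subset\R^n$ and numbers $0<\theta_j\le\theta$ with the following properties.
\begin{enumerate}
\item The pole of $g_j$ has distance at least $c$ from $S_j$. For $x\in S_j$,
\[
c\theta_j\le|g_j'(x)|\le\theta_j,\qquad\dist(g_jx,\Lambda)\le\theta_j\dist(x,\Lambda).
\]
\item All but finitely many branches belong to one of finitely many \emph{cusp families}. Such a family consists of the elements $g_l$, $|l|\ge l_0$, attached by {\rm(G2)} to a parabolic point $p$, with a common set $S\not\ni p$ and with $\theta_l\asymp|l|^{-2}$.
\item For each $N$ there are smooth functions $\psi_j\ge0$ supported in $S_j$, with $[\psi_j]_{x,r}\le e^{CNr}$ for $r\le c$, and a cutoff $\chi_0$ vanishing near $\Lambda$, such that
\[
\chi_0+\sum_j\psi_j\circ g_j^{-1}=1\qquad\text{on }\Gamma U.
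\]
Within a cusp family, $\psi_l=\psi$ is independent of $l$ for $|l|\ge C$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $x\in\Lambda$ be conical. By (G1) there are $g\in\Gamma$ and a closed ball about $g^{-1}x$ on which $|g'|\le\theta$. Let $S$ be the concentric closed ball of half the radius. A nearest limit point to any point of $S$ lies in the larger ball, so $(g,S,\theta)$ satisfies (1). Let $V_x$ be the interior of $gS$.

Let $p$ be parabolic. Take a compactly supported cutoff $\chi(u)$ on $\R^k$ whose $\LL$-translates sum to $1$. By (G2), the points of $\kappa(\cK\setminus\{p\})$ with $u\in\supp\chi$ lie in a fixed compact subset of $\R^n\setminus\{0\}$. Let $\widetilde\chi(z)$ be a cutoff equal to $1$ on this set and compactly supported in $\R^n\setminus\{0\}$. Then $\psi:=(\chi\widetilde\chi)\circ\kappa$ is supported in a fixed compact set $S\subset\R^n\setminus\{p\}$, and
\[
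\sum_{l\in\LL}\psi\circ g_l^{-1}=1\qquad\text{on }\cK\setminus\{p\}.
\]
As $l\to\infty$, the pole of $g_l$ and the set $g_lS$ tend to $p$. Moreover $|g_l'(x)|=|\kappa'(x)|\,|\sigma_l\kappa x|^{-2}\asymp|l|^{-2}$ on compact subsets of $\R^n\setminus\{p\}$.

For each $x\in S$ there is $x'\in\Lambda$ with $|x'-p|\ge c$ and $|x-x'|\le C\dist(x,\Lambda)$. Indeed, take a nearest limit point if $\dist(x,\Lambda)\le\frac12\dist(S,p)$, and a fixed point of $\Lambda\setminus\{p\}$ otherwise. The identity $|gx-gx'|^2=|g'(x)||g'(x')||x-x'|^2$ now gives (1) with $\theta_l=C|l|^{-2}$ for $|l|\ge l_0$, if $l_0$ is large. Let $V_p$ be a ball about $p$ which misses $g_lS$ for all $|l|<l_0$.

Cover $\Lambda$ by finitely many of these sets $V_{x_i}$, with distinct $x_i$. We still have a cover after removing from each of them small closed balls about the other points $x_{i'}$. Choose cutoffs $\chi_i$ supported in the resulting sets such that $\chi_0:=1-\sum_{i\ge1}\chi_i$ is a cutoff vanishing near $\Lambda$. Then $\chi_i=1$ near $x_i$. To a conical point $x_i$ attach the function $\chi_i\circ g$, and to a parabolic one attach the functions $\psi\cdot(\chi_i\circ g_l)$, $|l|\ge l_0$. These satisfy (3); the bound on $[\psi_j]_{x,r}$ follows from \eqref{moeb} with $s=0$.
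\end{proof}

By (2) we have $\sum_j\theta_j^{\,\alpha}<\infty$ for every $\alpha>k_*/2$.

We fix the parameters in the following order. Choose $0<\eps\le\frac13$ with
\begin{equation}\label{epsilon}
\delta-n\eps>k_*/2,
\end{equation}
and apply Proposition~\ref{branches} with $\theta:=(2C_1)^{-6/\eps}$. Choose $a\ge1$ such that $2|g_j'|^{-3}\le\theta_j^{-a}$ on $S_j$ for all $j$. Put
\[
N:=\Big\lceil\frac{6(a+1)R}{\eps}\Big\rceil,\qquad r:=\frac{r_0R}{R+|T|},\qquad s_0:=R+iT,\qquad\DD:=\{|s-s_0|<4R\},
\]
where $r_0>0$ is a small constant. Finally, we assume that $R$ exceeds a large constant. This suffices for Theorem~\ref{main}, because $N_X(R,T)$ is increasing in $R$.

On $\DD$ we have $\Rea s\ge-3R$ and $(N+|s|)r\le Cr_0R$, with $C$ independent of $r_0$. For small $r_0$, \eqref{moeb} therefore gives, for $x\in S_j$ and $s\in\DD$,
\begin{equation}\label{basic}
[\psi_j\pi_s(g_j)f]_{x,r}\le2^R|g_j'(x)|^{\Rea s}[f]_{g_jx,\,2n\theta_jr}\le\theta_j^{-aR}\,[f]_{g_jx,\,2n\theta_jr}.
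\end{equation}
Since $2n\theta_j\le1$ and $W(g_jx)\le W(x)$, the \emph{transfer operator}
\[
\TO_sf:=\sum_j\psi_j\,\pi_s(g_j)f
\]
is bounded on $\cB$ and holomorphic for $s\in\DD$ with $\Rea s>k_*/2$. As $R$ is large,
\begin{equation}\label{centre}
\|\TO_s\|\le2^R\sum_j\theta_j^{R-1}\le\tfrac1{10}\qquad\text{for }|s-s_0|\le1.
\end{equation}

\subsection{Finite rank approximation near the limit set}\label{sec:approx}

We divide the branches into three types, and attach to each branch a scale $\tau_j$ and an approximation operator $\Pi^j$. For small $r_0$, all branches of types II and III belong to cusp families.

\emph{Type I: $\theta_j\ge r$.} The set $Y_j:=g_jS_j\cap\Lambda(r)$ is covered by $C(\theta_j/r)^\delta$ balls of radius $r$. This is clear if $\theta_j\le Cr$. Otherwise, note that $g_j$ scales distances by a factor $\asymp\theta_j$ on the $c$-neighbourhood $S_j'$ of $S_j$. Hence $Y_j$ lies within distance $r$ of $g_j(\Lambda\cap S_j')$, and Proposition~\ref{cover} applies with $\rho=r/\theta_j$. Let $\Pi^j$ be given by Lemma~\ref{taylor}(2) for $Y_j$ and $\tau_j:=\theta_j^\eps r$. By \eqref{basic}, the operator $\cF^j_s:=\psi_j\pi_s(g_j)\Pi^j$ satisfies
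\begin{equation}\label{typeI}
\rank\cF_s^j\le CN^nr^{-\delta}\theta_j^{\,\delta-n\eps},\qquad\|\cF^j_s\|\le\theta_j^{-CN}.
\end{equation}

\emph{Type II: $r^3\le\theta_j<r$.} Here $\kappa(g_jS)\subset\{|y|\le C,\ |u|\ge cr^{-1/2}\}$, so
\[
g_jS\subset p+\{|y|\le Cr,\ |u|\le Cr^{1/2}\}.
\]
The union $Y$ of the sets $g_jS_j\cap\Lambda(r)$ over all branches of type II is thus covered by $Cr^{-k_*/2}$ balls of radius $r$. For all these branches we use the same operator $\Pi^j$, given by Lemma~\ref{taylor}(2) for $Y$ and $\tau_j:=r^{1+\eps}$. There are at most $r^{-C}$ of them, so the sum $\cF^{\rm II}_s$ of the operators $\psi_j\pi_s(g_j)\Pi^j$ satisfies
\begin{equation}\label{typeII}
\rank\cF_s^{\rm II}\le CN^nr^{-k_*/2-n\eps},\qquad\|\cF_s^{\rm II}\|\le r^{-CN}.
\end{equation}

\emph{Type III: $\theta_j<r^3$.} Put $\tau_j:=\theta_j^{\eps/3}r$ and $\Pi^j:=\Pi_p$, where $p$ is the parabolic point of the family. For $x\in S_j$ and small $r_0$ we have $|g_jx-p|\le C\theta_j^{1/2}\le C\theta_j^{1/6}r\le\tau_j$, and also $\psi_j=\psi$.

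\begin{propo}\label{small}
The series $\cE_s:=\sum_j\psi_j\pi_s(g_j)(1-\Pi^j)$ defines a holomorphic family of operators on $\cB$ for $s\in\DD$, and $\|\cE_s\|\le\frac1{10}$.
\end{propo}

\begin{proof}
For all three types, $2n\theta_jr\le\tau_j\le\theta_j^{\eps/3}r$. Let $\|f\|\le1$ and $x\in S_j$. If $g_jx\in\Lambda(r)$, which is always the case for type III, Lemma~\ref{taylor} gives
\[
[f-\Pi^jf]_{g_jx,\tau_j}\le(C_1\theta_j^{\eps/3})^N.
\]
Otherwise $W(g_jx)\le\theta_j^NW(x)$, and so
\[
[f-\Pi^jf]_{g_jx,\tau_j}\le W(g_jx)+C_1^N\le(2C_1\theta_j)^NW(x).
\]
By the choice of $\theta$ and $N$, both bounds are at most $\theta_j^{\eps N/6}W(x)\le\theta_j^{(a+1)R}W(x)$. By \eqref{basic}, the $j$-th term of $\cE_s$ has norm at most $\theta_j^R$. We sum as in \eqref{centre}.
\end{proof}

\subsection{Meromorphic continuation and twisted lattice sums}\label{sec:merom}

There are only finitely many branches of types I and II. It remains to continue, for each cusp family, the operator
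\[
\cF_s^pf:=\psi\sum_{l\text{ of type III}}\pi_s(g_l)\,\Pi_pf,\qquad\Rea s>k/2.
\]
From now on $Q$ denotes a quantity of the form $r^{-CN}$, where $C$ may change from line to line. It absorbs factors $C^N$.

\begin{propo}\label{tail}
The family $\cF^p_s$ extends meromorphically to $\DD$, with at most simple poles, all contained in $\frac12(k-\N_0)$. It factors through $\Pi_p$. Moreover $\cF_s^p=\sum_{i=0}^q\cF^p_{s,i}$ with $q\le CN^n$, where
\begin{enumerate}
\item $\rank\cF^p_{s,0}\le N^n$ and $\|\cF^p_{s,0}\|\le Q\,\big(1+\dist(s,\frac12\Z)^{-1}\big)$;
\item for $i\ge1$ we have $\rank\cF^p_{s,i}\le1$ and $\|\cF^p_{s,i}\|\le Q\,\omega_i$, with numbers $\omega_i\ge1$ satisfying
\[
\sum_{i=1}^q\log\omega_i\le CR^{n+1}+CD_X(7R).
\]
\end{enumerate}
\end{propo}

\begin{proof}
Write $\Pi_pf=\sum_{|\alpha|<N}c_\alpha(f)(x-p)^\alpha$, so that $|c_\alpha(f)|\le Q\|f\|$. Let $\eta$ be a cutoff which vanishes for $|z|\le1$ and equals $1$ for $|z|\ge\frac32$, and put
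\[
F_\alpha(z):=\eta(z)\,z^\alpha|z|^{-2s-2|\alpha|}.
\]
For $l$ of type III we have $\pi_s(g_l)(x-p)^\alpha=\pi_s(\kappa)(F_\alpha\circ\sigma_l)$ near $S$. By \eqref{moeb},
\[
\|\psi\,\pi_s(\kappa)\Phi\|\le Q\,|\Phi|_*,\qquad\text{where }|\Phi|_*:=\sup_{z\in\kappa S}[\Phi]_{z,1}.
\]
Thus we have to study $\sum_lF_\alpha\circ\sigma_l$ in the seminorm $|\cdot|_*$. All contributions of size at most $Q$ will be put into $\cF^p_{s,0}$. We write $F=F_\alpha$ and $\langle z\rangle=1+|z|$.

For $|z|\ge1$, the holomorphic extension of $z^\alpha|z|^{-2s-2|\alpha|}$ to the polydisc of radius $r|z|$ about $z$ is bounded by $C^Ne^{C|s|r}|z|^{6R}$. Cauchy's estimates and the Leibniz rule give
\begin{equation}\label{symbol}
|\partial^\mu F(z)|\le QN^{|\mu|}\langle z\rangle^{6R-|\mu|}\qquad(|\mu|\le3N,\ s\in\DD).
\end{equation}
The $l\in\LL$ which are not of type III satisfy $|l|\le Cr^{-3/2}$, and by \eqref{symbol} they contribute at most $Q$ in total. We may therefore sum over the whole lattice.

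\emph{Step 1: expansion in $y$.} Let $K:=\lceil6R\rceil+k+1\le N$, and let $F^\flat$ be $F$ minus its Taylor polynomial in $y$ at $y=0$ of degree less than $K$. For bounded $y$ and $|\mu|\le N$, apply Taylor's formula of order $\max(K-|\mu_y|,0)$ to $\partial^\mu F$. With \eqref{symbol} and $N^i/i!\le e^N$ this gives
\[
|\partial^\mu F^\flat(y,u)|\le QN^{|\mu|}\langle u\rangle^{6R-K}\le QN^{|\mu|}\langle u\rangle^{-k-1}.
\]
Hence $\sum_l|F^\flat\circ\sigma_l|_*\le Q$, with uniform convergence on $\DD$.

Using the dual basis of $\LL$, regard the angles $\lambda_\beta$ as elements of $\R^k/\LL^*$. Choose complex linear forms in $y-y_*$ which diagonalize the matrices $A_l$, and let $m_\beta(y)$ be the monomials in these forms. Then $m_\beta\circ\sigma_l=e(\lambda_\beta\cdot l)\,m_\beta$. In degrees less than $K$, the change of basis from $y^\beta$ to $m_\beta$ has coefficients at most $C^N$. Thus
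\[
F-F^\flat=\sum_{|\beta|<K}m_\beta(y)H_\beta(u),\qquad
|\partial^\mu H_\beta(u)|\le QN^{|\mu|}\langle u\rangle^{6R-|\mu|}\quad(|\mu|\le2N).
\]
For $|u|\ge2$, each $H_\beta$ is a sum of homogeneous functions $H_{\beta,i}$ of degree $-2s-i$, $0\le i<2N$. These are entire in $s$ and, for $s\in\DD$, bounded by $Q$ on $|u|=2$.

\emph{Step 2: Poisson summation.} For $\Rea s>k/2$,
\begin{equation}\label{poisson}
\sum_{l\in\LL}(m_\beta H_\beta)\circ\sigma_l=\frac1{\operatorname{vol}(\R^k/\LL)}\sum_{\xi\in\LL^*-\lambda_\beta}\widehat H_\beta(\xi)\,m_\beta(y)\,e(\xi\cdot u).
\end{equation}
If $\xi\ne0$, we integrate by parts $2N$ times in the direction of the largest coordinate of $\xi$. This continues $\widehat H_\beta(\xi)$ holomorphically to $\DD$, with
\[
|\widehat H_\beta(\xi)|\le Q\,(N/|\xi|)^{2N}.
\]
We also have $|m_\beta\,e(\xi\cdot u)|_*\le C^N\max(1,|\xi|/N)^N$. So the terms of \eqref{poisson} with $|\xi|>N$ converge uniformly on $\DD$ and contribute at most $Q$. If $\xi=0$ occurs, then
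\[
\widehat H_\beta(0)=\int_{|u|\le2}H_\beta+\sum_{0\le i<2N}\frac2{2s+i-k}\int_{|u|=2}H_{\beta,i}.
\]
This gives the poles. We put these terms into $\cF^p_{s,0}$ as well. Since $\cF^p_{s,0}$ factors through $\Pi_p$, we obtain (1).

\emph{Step 3: the large modes.} There remain at most $CN^n$ pairs $(\beta,\xi)$ with $|\beta|<K$ and $0<|\xi|\le N$. After summation over $\alpha$, each pair gives an operator whose range is spanned by $\psi\,\pi_s(\kappa)(m_\beta\,e(\xi\cdot u))$. Its norm is at most $Q\omega$, where $\omega:=(N/|\xi|)^{2N}$.

A translate of $\LL^*$ has at most one point with $|\xi|<c$. If this point is not $0$, then $b_\beta\neq0$ and $|\xi|\ge cb_\beta$. Dyadic summation gives $\sum_{c\le|\xi|\le N}\log(N/|\xi|)\le CN^k$. As $|\beta|<K$ implies $|\beta|\le7R$, we obtain
\[
\sum\log\omega\le CN^{n+1}+2N\sum_{|\beta|\le7R,\ b_\beta\ne0}\log\frac1{b_\beta}.
\]
Since $N\asymp R$, this proves (2).
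\end{proof}

\subsection{Determinants and resonances}\label{sec:det}

We have continued $\TO_s$ meromorphically to $\DD$ in the form
\[
\TO_s=\cE_s+\cF_s,\qquad\cF_s:=\sum_{j\text{ of type I}}\cF^j_s+\cF^{\rm II}_s+\sum_p\cF^p_s.
\]
Put $V_s:=(1-\cE_s)^{-1}$. Then $\|V_s\|\le2$ and $1-\TO_s=V_s^{-1}(1-V_s\cF_s)$. Define
\[
Z(s):=\det(1-V_s\cF_s).
\]
The next inequality takes the place of the determinant inequality in \cite[Section 2.3]{NPS}.

\begin{lem}\label{det}
Let $F_1,\dots,F_q$ be finite-rank operators on a Banach space, and let $\omega_i\ge1$ satisfy $\sum_i\|F_i\|/\omega_i\le1$. Then
\[
\log\Big|\det\Big(1-\sum_iF_i\Big)\Big|\le\sum_i\rank(F_i)\log(2\omega_i).
\]
\end{lem}

\begin{proof}
Equip the direct sum $E$ of the ranges of the $F_i$ with the $\ell^1$ norm. The determinant equals that of $1-\mathbf F$ on $E$, where $\mathbf F(v)_i=F_i\sum_jv_j$. After dividing the $i$-th block row of $1-\mathbf F$ by $\omega_i$, we have an operator of norm at most $2$. Its determinant has modulus at most $2^{\dim E}$.
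\end{proof}

We also need the local McMillan degree. For a meromorphic operator family $F$ near a point $s_1$, let $\deg F$ be the dimension of the space of principal parts of $F(s)v(s)$ at $s_1$, where $v$ ranges over holomorphic germs. The degree is subadditive under sums and products. At a simple pole it is the rank of the residue. For a square matrix $M$ with $\det M\not\equiv0$, the Smith normal form gives
\[
\deg M^{-1}-\deg M=\ord_{s_1}\det M.
\]

\begin{propo}\label{zeros}
The function $Z$ is meromorphic on $\DD$ and has at most $CR^{n+1}r^{-\delta}+CD_X(7R)$ zeros in $|s-s_0|\le2R$. The family $(1-\TO_s)^{-1}$ is meromorphic on $\DD$, and at each $s_1\in\DD$,
\begin{equation}\label{degree}
\deg(1-\TO_s)^{-1}\le\ord_{s_1}Z+CR^n\,\mathbf 1_{\frac12\Z}(s_1).
\end{equation}
\end{propo}

\begin{proof}
By \eqref{epsilon}, \eqref{typeI}, \eqref{typeII} and Proposition~\ref{tail}, we have $\rank\cF_s\le CN^nr^{-\delta}$. By \eqref{centre} and Proposition~\ref{small}, we have $\|V_{s_0}\cF_{s_0}\|\le\frac12$. Hence
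\begin{equation}\label{below}
\log|Z(s_0)|\ge-CN^nr^{-\delta}.
\end{equation}

The operator $\cF_s$ depends on a finite set of Taylor coefficients which is independent of $s$. So $V_s\cF_s=I_sJ$ with a fixed surjection $J\colon\cB\to\C^m$ and a meromorphic family $I_s\colon\C^m\to\cB$. The poles of $I_s$ are simple, lie in $\frac12(n-\N_0)$, and have residues of rank at most $CN^n$. With $M_s:=1-JI_s$ we have
\[
Z(s)=\det M_s,\qquad(1-\TO_s)^{-1}=(1+I_sM_s^{-1}J)\,V_s.
\]
Thus $\deg(1-\TO_s)^{-1}\le\ord Z+2\deg I_s$, which is \eqref{degree}. Also $\ord Z\ge-\deg I_s$. Therefore $Z$ has at most $CR^{n+1}$ poles in $\DD$, all at distance at least $R/2$ from $s_0$.

Since $\DD$ contains $O(R)$ points of $\frac12\Z$, there is a circle about $s_0$, of radius between $3R$ and $\frac72R$, which has distance at least $c$ from $\frac12\Z$. On this circle we apply Lemma~\ref{det} to the operators
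\[
V_s\cF^j_s,\qquad V_s\cF^{\rm II}_s,\qquad V_s\cF^p_{s,0},\qquad V_s\cF^p_{s,i}\quad(i\ge1),
\]
with the weights $\theta_j^{-CN}$, $Q$, $Q$ and $Q\omega_i$ respectively. The hypothesis of the lemma holds once the constants in these weights are large. We obtain
\[
\log|Z(s)|\le CN^{n+1}\Big(r^{-\delta}\sum_j\theta_j^{\,\delta-n\eps}\log\frac1{\theta_j}+r^{-k_*/2-n\eps}\log\frac1r\Big)+CD_X(7R).
\]
By \eqref{epsilon}, the bracket is $O(r^{-\delta})$. The bound on the number of zeros now follows from \eqref{below} and Jensen's formula for meromorphic functions.
\end{proof}

It remains to pass from $\TO_s$ to the resolvent. We do this through Eisenstein series.

\begin{propo}\label{mult}
If $|s_1-s_0|\le2R$, then $m_X(s_1)\le\ord_{s_1}Z+CR^n\,\mathbf 1_{\frac12\Z}(s_1)$.
\end{propo}

\begin{proof}
\emph{Step 1: Eisenstein series.} For $x\in U$, $f\in\cB$ and $\Rea s\ge n$ put
\[
\mu_{s,x}(f):=\sum_{\gamma\in\Gamma}|\gamma'(x)|^sf(\gamma x).
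\]
The series converges absolutely and uniformly in $x$. Indeed, the sets $\gamma U$ are disjoint and lie in $\cK$, and the poles of the $\gamma$ stay away from $U$, so $\sum_\gamma\sup_U|\gamma'|^n<\infty$. The chain rule gives $\mu_{s,x}(\psi_j\pi_s(g_j)f)=\mu_{s,x}((\psi_j\circ g_j^{-1})f)$. Proposition~\ref{branches}(3) then gives $\mu_{s,x}((1-\TO_s)f)=\mu_{s,x}(\chi_0f)$. By \eqref{centre},
\begin{equation}\label{renewal}
\mu_{s,x}(f)=\mu_{s,x}\big(\chi_0(1-\TO_s)^{-1}f\big)\qquad(|s-s_0|\le1).
\end{equation}
On the right only a fixed finite set of $\gamma$ contributes, because $\chi_0$ vanishes near $\Lambda$.

For $w=(t',x')$ let $P(w,x):=t'/(t'^2+|x-x'|^2)$, so that $P(\gamma^{-1}w,x)=|\gamma'(x)|P(w,\gamma x)$. Fix $\chi\in C_0^\infty(\R^n)$ equal to $1$ on $\cK$. For $\varphi\in C_0^\infty(\Hh^{n+1})$ put
\[
B_s\varphi(x):=\Gam(s)\,\chi(x)\int P(w,x)^s\varphi(w)\,dw,\qquad E(s,x):=\mu_{s,x}(B_s\varphi).
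\]
The family $B_s\varphi\in\cB$ is meromorphic, with simple poles in $-\N_0$. Its residue at $-j$ is $\chi$ times a polynomial of degree at most $2j$. By \eqref{renewal}, $E$ extends meromorphically to $\DD$ with values in $C(U)$. By \eqref{degree}, it is holomorphic at $s_1$ for all $\varphi$ in a subspace of codimension at most
\[
\ord_{s_1}Z+CR^n\,\mathbf 1_{\frac12\Z}(s_1).
\]

The map $\varphi\mapsto\varphi^\Gamma:=\sum_\gamma\varphi\circ\gamma$ is onto $C_0^\infty(X)$. So it suffices to show that $R_X(s)\varphi^\Gamma$ has zero residue at $s_1$ for every $\varphi$ in this subspace. We fix such a $\varphi$. The rest of the proof is qualitative, and constants may depend on all the data.

\emph{Step 2: recovering the resolvent.} Let $\Delta_x=-\sum_i\partial_{x_i}^2$ and put
\[
\cG_sf(t,x):=\frac{t^s}{2\pi^{n/2}}\sum_{j\ge0}\frac{(t^2/4)^j\,\Delta_x^jf(x)}{j!\,\Gam(s-\frac n2+1+j)}.
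\]
If $f$ is holomorphic and bounded on the complex ball of radius $\rho$ about $x$, then Cauchy's estimates show that the series converges for $t<c_n\rho$, locally uniformly in $s\in\C$.

By \cite[Lemma 2.1]{GZb}, the resolvent kernel of $\Hh^{n+1}$ is
\[
G_s(w_1,w)=\frac{2^{-s-1}}{\pi^{n/2}}\sum_{j\ge0}\frac{4^{-j}\,\Gam(s+2j)}{j!\,\Gam(s-\frac n2+1+j)}\,\cosh^{-s-2j}d(w_1,w).
\]
Let $\Rea s>n$ and $w_1=(t,x)$. Away from $w$, the function $t^{-s}G_s$ is real-analytic up to $t=0$ and even in $t$. In its expansion $\sum_jt^{2j}f_j(x)$, the formula above and the eigenvalue equation give
\[
f_0=\frac{\Gam(s)P(w,\cdot)^s}{2\pi^{n/2}\,\Gam(s-\frac n2+1)},\qquad 4j\big(s-\tfrac n2+j\big)f_j=\Delta_xf_{j-1}.
\]
Hence $G_s((t,x),w)=\Gam(s)\,\cG_s[P(w,\cdot)^s](t,x)$ whenever $t$ is less than a small multiple of the Euclidean distance from $w$ to $(0,x)$.

The set $\Gamma\supp\varphi$ has positive Euclidean distance from $\{0\}\times U$. So for $w$ in this set and $|s-s_0|\le1$, the functions $P(w,\cdot)^s$ extend holomorphically to a fixed complex neighbourhood of $U$, where they are bounded by $C\sup_UP(w,\cdot)^{\Rea s}$. We sum over $\Gamma$. It follows that for $|s-s_0|\le1$ the function $E(s,\cdot)$ is holomorphic and bounded on this neighbourhood, and
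\begin{equation}\label{recover}
R_X(s)\varphi^\Gamma(t,x)=\cG_s[E(s,\cdot)](t,x)\qquad(x\in U,\ 0<t<c).
\end{equation}

\emph{Step 3: propagation of analyticity.} We use Bernstein's argument for separately analytic functions. Choose a polynomial $q$ with $q(s_1)\ne0$ such that $q(s)E(s,\cdot)$ has no poles in $|s-s_0|\le3R$. Expand this function in products of Chebyshev polynomials on the cube $U$, with coefficients $E_\nu(s)$, $\nu\in\N_0^n$. These are holomorphic and uniformly bounded on $|s-s_0|\le3R$. By Step 2 they are $O(e^{-c|\nu|})$ on $|s-s_0|\le1$. By the three circles theorem they are $O(e^{-c'|\nu|})$ on $|s-s_0|\le\frac52R$, with $c'>0$. So $qE$ extends holomorphically to the product of $\{|s-s_0|<\frac52R\}$ with a complex neighbourhood of $U$.

Consequently, for $x\in U$ and small $t$, identity \eqref{recover} persists on this disc, and its right side is holomorphic at $s_1$. The residue of $R_X(s)\varphi^\Gamma$ at $s_1$ thus vanishes on an open set. It is annihilated by a power of $\Delta_X-s_1(n-s_1)$, so it is real-analytic, and hence zero.
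\end{proof}

To complete the proof of Theorem~\ref{main}, note that the disc $|s-iT|\le R$ lies in $|s-s_0|\le2R$ and contains $O(R)$ points of $\frac12\Z$. Propositions~\ref{zeros} and~\ref{mult} give
\[
N_X(R,T)\le CR^{n+1}r^{-\delta}+CD_X(7R),
\]
and $r^{-1}=r_0^{-1}(1+|T|/R)$. \qed

\section{Proof of the lower bound}

Throughout this section $n\ge3$, and $\Sigma=\Gamma_0\backslash\Hh^2$ is the thrice-punctured sphere. Its cusps have parabolic generators $g_1,g_2,g_3$ with $g_1g_2g_3=1$, and $\Gamma_0$ is free on $g_1,g_2$. Define $\nu\colon\Gamma_0\to\Z$ by $\nu(g_1)=\nu(g_2)=1$, so that $\nu(g_3)=-2$. Put
\[
\Gamma_A:=\{(g,A^{\nu(g)}):g\in\Gamma_0\}\subset\SO_0(2,1)\times\SO(n-1)\subset\SO_0(n+1,1).
\]
This group acts as $\Gamma_0$ on a totally geodesic plane. It is therefore discrete, torsion-free and geometrically finite, and its limit set is a circle. The manifold $X=X_A:=\Gamma_A\backslash\Hh^{n+1}$ has infinite volume and three cusps of rank one, with holonomies $A$, $A$, $A^{-2}$.

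We first count eigenvalues of twisted Laplacians on $\Sigma$, and then turn them into resonances of $X$.

\subsection{Twisted Laplacians}

Let $\lambda\in\R$ with $2\lambda\notin\Z$, and put $b:=\dist(\lambda,\Z)$. Let $\Delta_\lambda$ be the Laplacian on functions on $\Hh^2$ which satisfy $\phi(gz)=e(-\lambda\nu(g))\phi(z)$ and are square-integrable over $\Sigma$. The character is non-trivial at all three cusps, so $\Delta_\lambda$ has discrete spectrum.

\begin{lem}\label{eigen}
There is an absolute constant $c>0$ such that, for $R\ge1/c$, the operator $\Delta_\lambda$ has at least $c\,(R^2+R\log(1/b))$ eigenvalues $\frac14+\tau^2$ with $0<\tau\le R/2$.
\end{lem}

\begin{proof}
The three cusps have disjoint neighbourhoods $\{x+iy:x\in\R/\Z,\ y>1\}$. On a Fourier mode $\phi=e(\xi x)\sqrt y\,v(\log y)$ in such a neighbourhood, the squared norm is $\int_0^\infty|v|^2dt$ and the Dirichlet form is
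\begin{equation}\label{form}
\int_0^\infty\Big(|v'+\tfrac12v|^2+4\pi^2\xi^2e^{2t}|v|^2\Big)\,dt.
\end{equation}

For $v\ne0$, this exceeds $\frac14\int|v|^2$ if $|\xi|\ge\frac12$, and also if $v(0)=0$. Each cusp has at most one mode with $|\xi|<\frac12$. Cut the compact remainder of $\Sigma$ into finitely many simply connected Lipschitz domains. On each of them the twist is trivial, and there are finitely many Neumann eigenvalues $\le\frac14$. By the min-max principle, the number of eigenvalues $\le\frac14$ of $\Delta_\lambda$ is bounded independently of $\lambda$.

Test functions supported in a fixed embedded disc give at least $cR^2$ eigenvalues $\le\frac14+\frac14R^2$. In the first cusp there is a mode with $|\xi|=b$. If $L:=\log\frac1{2\pi b}$ is positive, then for $v\in H^1_0(0,L)$ the form \eqref{form} is at most $\int(|v'|^2+\frac54|v|^2)$. This gives at least $\lfloor LR/4\pi\rfloor$ eigenvalues $\le\frac54+\frac1{16}R^2\le\frac14+\frac14R^2$. We take the larger of the two counts and subtract the eigenvalues $\le\frac14$.
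\end{proof}

\subsection{Separation of variables}

In Fermi coordinates $(\rho,z,v)\in(0,\infty)\times\Hh^2\times S^{n-2}$ about the invariant plane, the metric of $\Hh^{n+1}$ is
\[
d\rho^2+\cosh^2\!\rho\;g_{\Hh^2}+\sinh^2\!\rho\;g_{S^{n-2}}.
\]
Choose an orthogonal basis of spherical harmonics $Y$ on $S^{n-2}$ consisting of eigenvectors of $A$, say $Y(Av)=e(\lambda)Y(v)$. We consider only those with $2\lambda\notin\Z$; they have degree $m\ge1$. For each of them choose an orthonormal eigenbasis $(\phi)$ of $\Delta_\lambda$, with eigenvalues $\frac14+\tau^2$. The following computation is of P\"oschl--Teller type, as for the funnel in \cite{GZa}.

\begin{propo}\label{separate}
For every $s_1\in\C$, the multiplicity $m_X(s_1)$ is at least the number of triples $(Y,\phi,j)$ with $\tau>0$, $j\in\N_0$ and $s_1=\frac12-m-2j+i\tau$.
\end{propo}

\begin{proof}
The functions $F(\rho,z)Y(v)$ in $L^2(X)$ form a subspace $\mathcal H_Y$ which reduces $\Delta_X$. It is the orthogonal sum over $\phi$ of the spaces $\{f(\rho)\phi(z)Y(v)\}$. On such a space $\Delta_X$ acts as
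\[
-\partial_\rho^2-\big(2\tanh\rho+(n-2)\coth\rho\big)\partial_\rho+\frac{\frac14+\tau^2}{\cosh^2\rho}+\frac{m(m+n-3)}{\sinh^2\rho}
\]
in $L^2(\cosh^2\!\rho\,\sinh^{n-2}\!\rho\,d\rho)$. Put
\[
a_\pm:=\tfrac12\big(s+m-\tfrac12\pm i\tau\big),\qquad c_0:=m+\tfrac{n-1}2,\qquad c_\infty:=s-\tfrac n2+1.
\]
In the variable $\tanh^2\rho$, the equation with eigenvalue $s(n-s)$ is hypergeometric. The solution regular at $0$ and the solution decaying at $\infty$ for $\Rea s>n$ are
\begin{align*}
f_0&=\tanh^m\!\rho\,\cosh^{-s}\!\rho\;{}_2F_1(a_+,a_-;c_0;\tanh^2\rho),\\
f_\infty&=\tanh^m\!\rho\,\cosh^{-s}\!\rho\;{}_2F_1(a_+,a_-;c_\infty;\cosh^{-2}\rho)/\Gam(c_\infty).
\end{align*}
As $\rho\to0$ we have $f_\infty\sim\Gam(c_0-1)\Gam(a_+)^{-1}\Gam(a_-)^{-1}\rho^{m+2-2c_0}$. Computing the Wronskian at $0$, we find the Green function
\begin{equation}\label{green}
\frac{\Gam(a_+)\Gam(a_-)}{2\,\Gam(c_0)}\,f_0(\rho)\,f_\infty(\rho'),\qquad\rho<\rho'.
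\end{equation}
It is meromorphic in $s\in\C$. If $\tau>0$, it has a simple pole where $a_-=-j$, that is, at $s=\frac12-m-2j+i\tau$. There $s$ is not real, so neither $f_0$ nor $f_\infty$ vanishes on an interval.

To sum over $\phi$, fix compact intervals $I_0\subset\{0<\tanh\rho\le\frac1{10}\}$ and $I_1\subset\{\cosh\rho\ge10\}$. Let $s$ range over a compact set and let $\tau$ be large. Then $|(a_\pm)_i|\le(\tau)_i$ and $|\Gam(c_\infty+i)|^{-1}\le C4^i/i!$. So $|f_0|$ on $I_0$ and $|f_\infty|$ on $I_1$ are at most
\[
C\sum_{i\ge0}\Big(\frac{(\tau)_i}{i!}\Big)^2\,25^{-i}\le C\,(4/5)^{-2\tau}\le Ce^{\tau/2}.
\]
By Stirling's formula, $|\Gam(a_+)\Gam(a_-)|\le C\tau^Ce^{-\pi\tau/2}$. Hence \eqref{green} tends to $0$ uniformly on $I_0\times I_1$ as $\tau\to\infty$.

It follows that the restriction of $\mathbf 1_{I_1}R_X(s)\mathbf 1_{I_0}$ to $\mathcal H_Y$ is an orthogonal sum of rank-one operators which continues meromorphically to $\C$ in operator norm. By uniqueness of continuation, it agrees with the continued resolvent on the functions in $\mathcal H_Y\cap C_0^\infty(X)$ supported over $I_0$. These are dense in $\mathbf 1_{I_0}\mathcal H_Y$. Since different pairs $(Y,\phi)$ give orthogonal summands, the ranks of their residues add.
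\end{proof}

We can now prove Theorem~\ref{lower}. Let $\lambda_\beta$ and $b_\beta$ refer to the first cusp, and let $D_A(R)$ be its contribution to $D_X(R)$. The polynomials $|y|^{m+2j}\,Y(y/|y|)$ with $m+2j\le R/4$, where $Y$ runs through the whole basis, form an eigenbasis for $A$ of the polynomials on $\R^{n-1}$ of degree at most $R/4$. The corresponding numbers $\lambda$ are therefore the $\lambda_\beta$ with $|\beta|\le R/4$, with the same multiplicities. Lemma~\ref{eigen} and Proposition~\ref{separate} give
\[
N_X(R)\ge c\sum_{|\beta|\le R/4,\ 2\lambda_\beta\notin\Z}\Big(R^2+R\log\frac1{b_\beta}\Big).
\]

Since $A^2\ne1$, some angle satisfies $2\lambda_q\notin\Z$. Of two indices $\beta$ which differ by one in the $q$-th entry, at least one then satisfies $2\lambda_\beta\notin\Z$. So the sum has at least $cR^{n-1}$ terms. The omitted indices have $b_\beta\in\{0,\frac12\}$ and contribute $O(R^n)$ to $D_A(R/4)$. Hence, for large $R$,
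\[
N_X(R)\ge c\,\big(R^{n+1}+D_A(R/4)\big).
\]
The small divisors of the third cusp are the numbers $b_{2\beta}$, so $D_X(R/8)\le3D_A(R/4)$. This proves Theorem~\ref{lower}. \qed

\subsection{Conclusions}

In a fixed strip, cusps do not affect the fractal Weyl upper bound. In large discs, the only obstruction to the bound $O(R^{n+1})$ is the small divisor sum $D_X$, and this obstruction occurs in every dimension from four on. We have proved the matching lower bound only for the manifolds $X_A$, and we do not know whether $D_X$ gives a lower bound for every non-elementary group. Nor do we address lower bounds in Corollary~\ref{corfractal}.

\end{document}
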